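# An explicit ampleness criterion for all hyperkähler manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hassett and Tschinkel gave a numerical ampleness criterion for fourfolds of K3^[2] type by bounding the Beauville–Bogomolov squares of extremal curves. We prove an explicit bound for every hyperkähler manifold, of any dimension and deformation type. It makes the boundedness theorem of Amerik and Verbitsky effective. Under a lattice condition that holds in all known examples, the bound is linear in the dimension for a fixed Fujiki constant, and this order of growth is optimal. We also prove a sharp bound for lines in Lagrangian projective spaces. Its equality case completes the proof of Song's formula for their cohomology classes in K3^[n] type.

## 1. Introduction

A *hyperkähler manifold* is a simply connected compact Kähler manifold $X$ such that $H^0(X,\Omega^2_X)$ is spanned by a symplectic form $\sigma$. Throughout, $\dim X=2n\ge4$. Let $q$ be the primitive integral Beauville–Bogomolov form on $\Lambda=H^2(X,\mathbb Z)$, and write $q(\alpha)=q(\alpha,\alpha)$. We normalize the Fujiki constant $c>0$ by
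$$\int_X\alpha^{2n}=c\,(2n-1)!!\,q(\alpha)^n .$$

Using $q$, we view $\Lambda^\vee=H_2(X,\mathbb Z)/\text{torsion}$ inside $\Lambda_{\mathbb Q}$. Let $\mathcal K_X\subset\mathrm{Pos}(X)\subset H^{1,1}(X,\mathbb R)$ be the Kähler cone and the positive cone.

A *wall class* is a primitive $R\in\Lambda^\vee$ that is MBM in the sense of [AV1]. This means that $R$ has type $(1,1)$, that $q(R)<0$, and that, up to monodromy, $R^\perp$ contains a facet of the Kähler cone of a bimeromorphic hyperkähler model of $X$. Wall classes cut out $\mathcal K_X$, so a lower bound on $q(R)$ gives a numerical ampleness criterion.

### Previously known results

*Known deformation types.* Hassett and Tschinkel [HT1] showed that in K3^[2] type, ampleness can be tested on classes of square $-\frac12,-2,-\frac52$. The walls in K3^[n] type were determined by Bayer–Macrì, Bayer–Hassett–Tschinkel and Mongardi [BM, BHT, Mo]. They satisfy the sharp bound $q(R)\ge-\frac{n+3}2$ proposed in [HT2]. The other known types are treated in [Yo, MR, MO]. These higher-dimensional results use explicit models of the deformation type.

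*Arbitrary deformation types.* Walls coming from exceptional divisors are bounded, because their reflections are integral [Ma2]. For general walls, Amerik and Verbitsky [AV2, AV3] proved that $q(R)$ is bounded on each deformation type with $b_2\ge5$. Their proof uses homogeneous dynamics and gives no value for the bound. The recent finiteness theorem for deformation types with $b_2\ge5$ [EM, EFGMS] makes the bound uniform in each dimension, again without a value. To my knowledge, no explicit bound for general walls was known.

### New results

Let $U(\delta)$ denote the lattice with Gram matrix $\left(\begin{smallmatrix}0&\delta\\ \delta&0\end{smallmatrix}\right)$, where $\delta\ge1$.

**Theorem A.** *Let $R$ be a wall class on a hyperkähler manifold of dimension $2n$.*

*(a) With no further hypothesis,*
$$-q(R)\le\max\left\{4,\ 2\sqrt{c\,\frac{(2n-2)!}{(n-2)!}}\right\}.$$

*(b) Suppose $\Lambda$ contains a sublattice $U(\delta)\oplus U(\delta)$, not necessarily primitive. Then*
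$$-q(R)\ \le\ 2\max_{n/2<d\le n}\bigl(d!\,c\,\delta^n\bigr)^{1/d}\ \le\ (n+1)\,(c\,\delta^n)^{2/(n+1)},$$
*where $d$ runs over integers.*

By Meyer's theorem, (b) applies with some $\delta$ whenever $b_2\ge7$. In all known examples one can take $\delta=1$.

For $c=\delta=1$ the bound is $2(n!)^{1/n}\sim 2n/e$. The value $\frac{n+3}{2}$ occurs in K3^[n] type, so this bound is asymptotically within a factor $4/e<1.48$ of the best possible.

**Corollary 1.** *Let $\rho_0$ be the bound in (a), or the bound in (b) when it applies. Let $\kappa$ be a Kähler class on $X$, and put*
$$S=\{R\in\Lambda^\vee\cap H^{1,1}(X):\ q(\kappa,R)>0,\ \ q(R)\ge-\rho_0\}.$$
*Every $\alpha\in\mathrm{Pos}(X)$ that is positive on all $R\in S$ with $q(R)<0$ is Kähler. If $X$ is projective and $\kappa$ is ample, then $\overline{NE}_1(X)$ lies in the closed convex cone generated by $S$.*

This contains the main theorem of [HT1]. In K3^[2] type, (b) gives $-q(R)\le2\sqrt2$. The values of $-q$ on $\Lambda^\vee=U^3\oplus E_8(-1)^2\oplus\langle-\frac12\rangle$ lie in $2\mathbb Z\cup(\frac12+2\mathbb Z)$, so only $\frac12,2,\frac52$ remain.

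I do not claim that Theorem A is sharp in general. For Lagrangian projective spaces, which give the most negative walls in K3^[n] type, we do obtain a sharp bound. Put
$$r=\frac{(2n-1)\,q(\kappa)\int_X c_2(X)\kappa^{2n-2}}{24\int_X\kappa^{2n}} .$$
This is a positive deformation invariant, independent of $\kappa$. It equals $\frac{n+3}4$ in K3^[n] type.

**Theorem B.** *Let $P\cong\mathbb P^n$ be a Lagrangian submanifold of any hyperkähler manifold $X$, and let $\ell\in\Lambda^\vee$ be the class of a line in $P$. Then*
$$q(\ell)\ge-\frac{(n+3)^2}{8r}.$$
*If equality holds, then $[P]$ is the component in $H^{2n}(X)$ of $\exp\!\left(\frac{4r}{n+3}\ell\right)\mathrm{td}_X^{1/2}$.*

Bakker [Ba, Theorem 2] proved that $q(\ell)=-\frac{n+3}2$ on projective manifolds of K3^[n] type. So equality holds there, and we get the following.

**Corollary 2.** *On a projective manifold of K3^[n] type, the class of every Lagrangian $\mathbb P^n$ is the component in $H^{2n}$ of $e^\ell\,\mathrm{td}_X^{1/2}$.*

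Song conjectured this formula, and Oberdieck [Ob] proved it when $\ell$ is primitive. Imprimitive line classes do occur [Ba, Remark 28].

Finally, the constant of [HT1] is valid for all fourfolds once it is scaled by the Fujiki constant.

**Theorem C.** *On any projective hyperkähler fourfold, the statement about $\overline{NE}_1(X)$ in Corollary 1 holds with $\rho_0=\frac52\sqrt c$.*

Fourfolds with $b_2=23$ were recently shown to be of K3^[2] type [FWZ]. That paper also reports a classification for $b_2\ge5$ announced by Baji. Theorem C is independent of these results and includes the case $b_2=4$.

### Method

As in [HT1], we deform $X$ so that $R$ spans the rational $(1,1)$-classes. Crossing the wall $R^\perp$ then gives either an integral reflection or a flop. In both cases we construct an integral Hodge class $Z$ of some codimension $k$. Positivity on the graph of the flop shows that a certain multiplicative invariant satisfies $0<u(Z)\le(2/|q(R)|)^k$. Integrality bounds $u(Z)$ from below.

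The use of Riemann–Roch to gain factorials in the last step is modelled on [DHMV].

## 2. A very general deformation

We use the following results of [AV1, Theorems 1.17 and 1.19]; see also [Ma1, §5].

* **(W1)** A wall class remains a wall class under deformations on which it remains of type $(1,1)$.
* **(W2)** $\mathcal K_X$ is a connected component of the complement in $\mathrm{Pos}(X)$ of the hyperplanes $R^\perp$, where $R$ runs over the wall classes. Every component has the form $\gamma(\varphi^*\mathcal K_{X'})$. Here $\gamma$ is a Hodge isometry of $\Lambda$ preserving $\mathrm{Pos}(X)$, and $\varphi:X\dashrightarrow X'$ is a bimeromorphic map to a hyperkähler manifold.

Such a $\varphi$ is an isomorphism in codimension one, $\varphi^*$ is a Hodge isometry on $H^2(\,\cdot\,,\mathbb Z)$, and $X$ and $X'$ have the same Fujiki constant [Hu]. We also use the local Torelli theorem and the equality $H^{0,2d}(X)=\mathbb C\bar\sigma^d$ [Bea].

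In §§2–5, fix a wall class $R$ and put
$$\rho=-q(R)>0,\qquad x(\alpha)=q(\alpha,R),\qquad y(\alpha)=\tfrac12q(\alpha).$$
Since $R$ is primitive in $\Lambda^\vee$, the map $x:\Lambda\to\mathbb Z$ is surjective. The Fujiki relation reads
$$\int_Xe^\alpha=c\,\frac{y^n}{n!}.\tag{1}$$
The space $T=R^\perp\subset\Lambda_{\mathbb R}$ has signature $(3,b_2-4)$. The polynomials $x$ and $y$ are algebraically independent.

**Lemma 3.** *After a small deformation keeping $R$ of type $(1,1)$, the following hold.*

1. *Every rational $(1,1)$-class is a multiple of $R$.*
2. *A Hodge isometry of $\Lambda$ preserving $\mathrm{Pos}(X)$ is the identity or the reflection in $R$.*
3. *For every $W\in\bigoplus_dH^{d,d}(X,\mathbb Q)$, the function $\alpha\mapsto\int_XWe^\alpha$ is a polynomial in $x$ and $y$.*

*The same statements then hold on every bimeromorphic hyperkähler model of $X$.*

*Proof.* By local Torelli, the period planes of these deformations fill an open set of positive planes in $T$. Suppose $a,b$ span the period plane. A rational tensor on $\Lambda_{\mathbb Q}$ is a Hodge tensor exactly when it is killed by $a\wedge b\in\bigwedge^2T=\mathfrak{so}(T)$.

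As $(a,b)$ ranges over any nonempty open set, the elements $a\wedge b$ span $\mathfrak{so}(T)$. Hence a tensor not killed by $\mathfrak{so}(T)$ is Hodge only on a closed nowhere dense set of periods. There are countably many rational tensors. By Baire's theorem we can choose the period so that every rational Hodge tensor is $\mathfrak{so}(T)$-invariant. This condition depends only on the Hodge structure on $\Lambda$, so it passes to bimeromorphic models.

Statement (1) follows at once.

A Hodge isometry sends $R$ to $\pm R$ and commutes with $\mathfrak{so}(T)$. As $\dim T\ge3$, it acts on $T$ by $\pm1$. Since $T$ meets $\mathrm{Pos}(X)$, the sign is $+$ if the isometry preserves $\mathrm{Pos}(X)$. This proves (2).

In (3), the homogeneous parts of the polynomial are Hodge tensors. Write $\alpha=\tau-(x/\rho)R$ with $\tau\in T$. An $\mathfrak{so}(T)$-invariant polynomial in $\alpha$ is a polynomial in $x$ and $q(\tau)=2y+x^2/\rho$. ∎

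By (W1), it suffices to prove Theorem A for $X$ as in Lemma 3. We assume this until that proof is complete.

## 3. A multiplicative invariant of Hodge classes

**Lemma 4.** *Let $0\le d\le n$ and $W\in H^{d,d}(X,\mathbb Q)$. There is a number $u(W)$ such that, as polynomials in $x$ and $y$,*
$$\int_XWe^\alpha\equiv c\,u(W)\,x^d\frac{y^{n-d}}{(n-d)!}\pmod{y^{n-d+1}}.$$
*If $W'\in H^{d',d'}(X,\mathbb Q)$ and $d+d'\le n$, then $u(WW')=u(W)u(W')$.*

*Proof.* By Lemma 3(3) and homogeneity,
$$\int_XWe^\alpha=\sum_l a_l\,x^{2n-d-2l}y^l .$$
Choose a small deformation $X_1$ of $X$ whose symplectic class $\sigma_1$ has $x(\sigma_1)\neq0$. Identify the cohomology rings of $X$ and $X_1$, and put $\nu=q(\sigma_1,\bar\sigma_1)>0$.

On $X_1$, the $(0,2d)$-component of $W$ is $\mu(W)\bar\sigma_1^d$ for a scalar $\mu(W)$. Clearly $\mu(WW')=\mu(W)\mu(W')$.

We have $\sigma_1^{n+1}=0$, and (1) gives $\int\sigma_1^n\bar\sigma_1^n=c\,n!\,\nu^n$. So for $\alpha=\sigma_1+s\bar\sigma_1$ and $s\to0$,
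$$\int_XWe^\alpha=\frac{s^{n-d}}{n!\,(n-d)!}\int_XW\sigma_1^n\bar\sigma_1^{n-d}+O(s^{n-d+1})=\frac{c\,\mu(W)\,\nu^n}{(n-d)!}\,s^{n-d}+O(s^{n-d+1}).$$
On the other hand, $y(\alpha)=s\nu$ and $x(\alpha)=x(\sigma_1)+O(s)$. Comparing the two expansions gives $a_l=0$ for $l<n-d$, and
$$u(W)=\mu(W)\bigl(\nu/x(\sigma_1)\bigr)^d .$$
This expression is multiplicative. ∎

## 4. The class attached to a wall

Let $K^0(X)$ denote topological K-theory.

**Proposition 5.** *After possibly replacing $X$ by a bimeromorphic hyperkähler model and $R$ by $-R$, there are an integer $1\le k\le n$, an integral class $Z\in H^{k,k}(X,\mathbb Q)$, and an element $\xi\in K^0(X)$ with the following properties. Write $u=u(Z)$.*

* *(i) $\mathrm{ch}(\xi)$ is a sum of Hodge classes, and equals $Z$ plus terms of higher degree.*
* *(ii) $\int_XZe^\alpha=c\,u\,x^ky^{n-k}/(n-k)!$.*
* *(iii) $0<u\le(2/\rho)^k$.*
* *(iv) If $k=1$, then $\rho\le4$.*

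*Proof.* The only wall classes are $\pm R$. Choose the sign so that $\mathcal K_X=\mathrm{Pos}(X)\cap\{x>0\}$. By (W2),
$$\mathrm{Pos}(X)\cap\{x<0\}=\gamma(\varphi^*\mathcal K_{X'}).$$
By Lemma 3(2), $\gamma$ is the reflection in $R$ or the identity.

**The reflection case.** Here $\gamma(\alpha)=\alpha+2x(\alpha)R/\rho$ preserves $\Lambda$. Taking $x(\alpha)=1$ shows that $Z=2R/\rho$ lies in $\Lambda$.

Put $k=1$ and $\xi=[L]-1$, where $c_1(L)=Z$. Then (i) holds. Differentiating (1) in the direction $Z$ gives (ii) and (iii), with $u=2/\rho$. Since $q(Z)=-4/\rho$ is a nonzero integer, (iv) holds.

**The flop case.** Now let $\gamma$ be the identity. Identify $H^2(X',\mathbb Z)$ with $\Lambda$ by $\varphi^*$, so that
$$\mathcal K_{X'}=\mathrm{Pos}(X)\cap\{x<0\}.$$

*Step 1: an effective integral divisor.* Resolve $\varphi$ by a sequence $p:Y\to X$ of blow-ups along smooth centres. Let $p':Y\to X'$ be the resulting morphism. The manifold $Y$ is Kähler, and $p$ and $p'$ have the same exceptional prime divisors $E_i$.

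Since $H^2(Y,\mathbb Z)=p^*\Lambda\oplus\bigoplus\mathbb Z[E_i]$, we can write
$$p'^*\alpha-p^*\alpha=\sum_i l_i(\alpha)[E_i],\qquad l_i\in\Lambda^\vee .$$
Each $l_i$ vanishes on $\sigma$. By Lemma 3(1) and the primitivity of $R$, it is an integer multiple of $x$. Thus there is an exceptional divisor $E$ with integer coefficients such that
$$p'^*\alpha=p^*\alpha+x(\alpha)E\qquad\text{for all }\alpha.\tag{2}$$

Taking $\alpha\in\mathcal K_{X'}$ shows that $-E$ is $p$-nef. So $E$ is effective by the negativity lemma ([KM, Lemma 3.39]; see [Wa, Lemma 1.3] for the analytic version).

Moreover $E\ne0$. Otherwise (2) shows that $p'$ contracts every curve contracted by $p$. The fibres of $p$ are connected and projective, so $\varphi$ would be holomorphic. As it preserves the holomorphic volume forms, it would be an isomorphism. This contradicts $\mathcal K_X\neq\mathcal K_{X'}$.

Formula (2) is unchanged, with the same $E$, if we exchange $(X,p,R)$ and $(X',p',-R)$. We may therefore assume that
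$$k:=\operatorname{codim}p(E)\le\operatorname{codim}p'(E).$$
Since $E$ is exceptional, $k\ge2$, and (iv) is vacuous. Let $Z_1,\dots,Z_N$ be the components of $p(E)$ of codimension $k$.

*Step 2: for each $i$ there is a component $D_i$ of $E$ with $p(D_i)=Z_i$ on which $(p,p')$ is generically finite.*

Let $\Gamma$ be the normalization of the graph of $\varphi$, and let $\pi:Y\to\Gamma$ be the induced map. Choose an integral $(1,1)$-class $\lambda$ with $x(\lambda)>0$. By (2) and $H^1(Y,\mathcal O_Y)=0$, the line bundle $\mathcal O_Y(x(\lambda)E)$ is pulled back from $X\times X'$, hence from $\Gamma$.

Its canonical section descends to $\Gamma$, because $\pi_*\mathcal O_Y=\mathcal O_\Gamma$. So $\operatorname{Supp}E=\pi^{-1}(G)$ for a subset $G\subset\Gamma$ of pure codimension one. Some component of $G$ maps onto $Z_i$. Take $D_i$ to be its strict transform.

*Step 3: $k\le n$, and $\sigma^{n-k+1}$ vanishes on the smooth locus of each $Z_i$.*

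Coisotropy statements of this kind go back to Wierzba [Wi] and Namikawa. We give a direct proof.

Put $Z_i'=p'(D_i)$, so that $\dim Z'_i\le2n-k$. At a general point of $D_i$, the tangent space $V$ of $D_i$ embeds in $TZ_i\oplus TZ_i'$ and surjects onto both summands.

Let $2e$ be the rank of the form $p^*\sigma=p'^*\sigma$ on $V$. The symplectic forms then have rank $2e$ on both summands, and the radical of $V$ embeds in the sum of their radicals. Hence
$$2n-1-2e\le2(2n-k-2e).$$
This gives $e\le n-k$, which proves both claims.

*Step 4: definition of $Z$, and proof of (i) and (ii).* For $j\ge1$, the class $p_*(E^j)$ comes from $H_{4n-2j}(p(E),\mathbb Z)$. This group vanishes for $j<k$ and is generated by the $[Z_i]$ for $j=k$. Therefore
$$p_*(E^j)=0\quad(0<j<k),\qquad Z:=(-1)^{k-1}p_*(E^k)=\sum_i m_i[Z_i],\quad m_i\in\mathbb Z.\tag{3}$$

Let $f_i:\widetilde Z_i\to X$ be a Kähler resolution of $Z_i$. By the Atiyah–Hirzebruch Riemann–Roch theorem [AH], there is $\xi_i\in K^0(X)$ with
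$$\mathrm{ch}(\xi_i)=f_{i*}(\mathrm{td}_{\widetilde Z_i})\,\mathrm{td}_X^{-1}.$$
Then $\xi=\sum m_i\xi_i$ satisfies (i).

By Step 3, $Z\sigma^{n-k+1}=0$. So $\int Ze^{\alpha+s\sigma}$ has degree at most $n-k$ in $s$. Now
$$x(\alpha+s\sigma)=x(\alpha),\qquad y(\alpha+s\sigma)=y(\alpha)+s\,q(\alpha,\sigma).$$
Hence $\int Ze^\alpha$ has degree at most $n-k$ in $y$. Together with Lemma 4, this proves (ii).

*Step 5: proof of (iii).* Take $A\in\mathcal K_X$ and $B\in\mathcal K_{X'}$, and put $b=-x(B)>0$. Then $p'^*B=p^*B-bE$. Expanding and using (3), we get
$$\int_YE\,(p'^*B)^{k-1}(p^*A)^{2n-k}=b^{k-1}\int_XZA^{2n-k},\tag{4}$$
$$\int_Y(p'^*B)^k(p^*A)^{2n-k}=\int_XB^kA^{2n-k}-b^k\int_XZA^{2n-k}.\tag{5}$$

Represent $A$ and $B$ by Kähler forms. Their pullbacks are semipositive, so every component of $E$ contributes nonnegatively to the left side of (4).

The contribution of $D_1$ is strictly positive. Indeed, at a general point of $D_1$, the restriction of $p^*A$ has rank $2n-k$. Its kernel has dimension $k-1$, and $p'^*B$ is positive definite on this kernel by Step 2. Thus $\int ZA^{2n-k}>0$, and (ii) gives $u>0$.

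The left side of (5) is nonnegative, so
$$b^k\int_XZe^A\le\int_XB^ke^A .$$
By continuity this also holds for $B$ in the closure of $\mathcal K_{X'}$.

Choose $\omega\in\mathrm{Pos}(X)\cap R^\perp$ with $q(\omega)=\rho$, and take $B=\omega+R$. This class lies in the closure of $\mathcal K_{X'}$, with $q(B)=0$ and $b=\rho$. Since $y(A+sB)=y(A)+s\,q(A,B)$, differentiating (1) $k$ times gives
$$\int_XB^ke^A=c\,q(A,B)^k\frac{y(A)^{n-k}}{(n-k)!}.$$
Using (ii) and cancelling the positive factor $c\,y(A)^{n-k}/(n-k)!$, we obtain
$$u\,\rho^k\,x(A)^k\le q(A,B)^k\qquad\text{for all }A\in\mathcal K_X .$$
Finally, let $A$ tend to $\omega-R$. Then $x(A)\to\rho$ and $q(A,B)\to2\rho$, so $u\le(2/\rho)^k$. ∎

## 5. Proof of Theorem A

Let $k,Z,\xi,u$ be as in Proposition 5.

### Part (a)

In a basis of $\Lambda$, the polynomial
$$\int_XZ\alpha^{2n-k}=c\,u\,\frac{(2n-k)!}{(n-k)!}\;x^ky^{n-k}$$
has integer coefficients. The content of $x$ is $1$. The content of $y$ is $1$ if $q$ is even and $\frac12$ if $q$ is odd. By Gauss's lemma, $c\,u\,(2n-k)!/(n-k)!$ is a positive integer. By (iii),
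$$(\rho/2)^k\le c\,\frac{(2n-k)!}{(n-k)!}.$$
The right side decreases with $k$. If $\rho>4$, then $k\ge2$ by (iv), and so
$$(\rho/2)^2\le(\rho/2)^k\le c\,\frac{(2n-2)!}{(n-2)!}.\qquad∎$$

### Part (b)

**Lemma 6.** *Suppose $U(\delta)\oplus U(\delta)\subset\Lambda$. There is $y_0\in\mathbb Q$ such that, for all $s,t\in\mathbb Z$, some $\alpha\in\Lambda$ satisfies*
$$x(\alpha)=\delta s,\qquad y(\alpha)=\delta t+y_0s .$$

*Proof.* Identify $U(\delta)\oplus U(\delta)$ with the integer $2\times2$ matrices, so that $y=\delta\det$. Left and right multiplication by $SL_2(\mathbb Z)$ are isometries.

The restriction of $x$ has the form $M\mapsto\sum N_{ij}M_{ij}$ for an integer matrix $N$. By the Smith normal form, we may assume that $N$ is diagonal. The off-diagonal matrices then provide $e,f\in\Lambda$ with
$$x(e)=x(f)=q(e)=q(f)=0,\qquad q(e,f)=\delta .$$

Choose $\alpha_0\in\Lambda$ with $x(\alpha_0)=1$, and put
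$$\beta=\delta\alpha_0-q(\alpha_0,f)e-q(\alpha_0,e)f .$$
Then $\beta$ is orthogonal to $e$ and $f$. Also $x(\beta)=\delta$ and $q(\beta)=\delta\,q(\beta,\alpha_0)\in\delta\mathbb Z$. Take $y_0=y(\beta)$ and
$$\alpha=s\beta+e+\left(t-\binom s2\frac{q(\beta)}\delta\right)f .$$
Then $x(\alpha)=\delta s$ and $y(\alpha)=s^2y_0+\delta t-(s^2-s)y_0=\delta t+y_0s$. ∎

Let $j\ge0$ be an integer with $d:=jk\le n$. By (i) and Lemma 3(3), there is a polynomial $F$ with
$$F(x,y)=\int_X\mathrm{ch}(\xi^j)\,e^\alpha\,\mathrm{td}_X .$$
Every $\alpha\in\Lambda$ is the first Chern class of a topological line bundle. So the right side is an integer for all $\alpha\in\Lambda$, by the integrality theorem of [AH].

Give $x$ weight $1$ and $y$ weight $2$. All terms of $F$ have weight at most $2n-d$, and the part of weight $2n-d$ is $\int Z^je^\alpha$. By Lemma 4, the coefficient of $x^dy^{n-d}$ in $F$ is $c\,u^j/(n-d)!$.

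By Lemma 6, the polynomial
$$Q(s,t)=F(\delta s,\ \delta t+y_0s)$$
takes integer values on $\mathbb Z^2$. Give $s$ weight $1$ and $t$ weight $2$. The summand $y_0s$ affects only terms of weight less than $2n-d$. So all terms of $Q$ have weight at most $2n-d$, and the coefficient of $s^dt^{n-d}$ is $\delta^nc\,u^j/(n-d)!$.

Apply the finite difference operator $\Delta_s^d\Delta_t^{n-d}$. It kills $s^it^l$ unless $i\ge d$ and $l\ge n-d$. The only such monomial of weight at most $2n-d$ is $s^dt^{n-d}$. Therefore
$$\Delta_s^d\Delta_t^{n-d}Q=d!\,c\,\delta^n\,u^j\quad\text{is a positive integer.}\tag{6}$$
Combining (6) with (iii) gives
$$(\rho/2)^d\le d!\,c\,\delta^n\qquad\text{for every multiple }d\le n\text{ of }k .$$
The largest such multiple satisfies $d\ge k$ and $d>n-k$, hence $d>n/2$. This proves the first inequality in (b).

Taking $j=0$ in (6) shows that $c\,\delta^n\ge1$. For $n/2<d\le n$ we have $1/d\le2/(n+1)$. The arithmetic–geometric mean inequality gives $2(d!)^{1/d}\le d+1\le n+1$. This proves the second inequality. ∎

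### Proof of Corollary 1

From now on, $X$ is again arbitrary. Each wall class has nonzero pairing with $\kappa$, so up to sign it lies in $S$, by Theorem A. Hence the segment from $\kappa$ to $\alpha$ lies in $\mathrm{Pos}(X)$ and meets no wall. By (W2), $\alpha$ is Kähler.

Now let $X$ be projective and $\kappa$ ample. Let $\alpha\in NS(X)_{\mathbb R}$ be nonnegative on $S$. The set $S$ contains all integral classes in $\mathrm{Pos}(X)$, and the closed positive cone in $NS(X)_{\mathbb R}$ is self-dual. So $\alpha\in\overline{\mathrm{Pos}}(X)$.

By the first part, $\alpha+\varepsilon\kappa$ is Kähler for all $\varepsilon>0$. Thus $\alpha$ is nef. Passing to dual cones gives the statement about $\overline{NE}_1(X)$. ∎

## 6. Proof of Theorem B

Let $\widetilde H=\mathbb R\mathbf a\oplus\Lambda_{\mathbb R}\oplus\mathbb R\mathbf b$, graded in degrees $-2,0,2$. Extend $q$ to a form $(\ ,\ )$ for which $\mathbf a$ and $\mathbf b$ are isotropic and orthogonal to $\Lambda_{\mathbb R}$, with $(\mathbf a,\mathbf b)=-1$. Identify $\bigwedge^2\widetilde H$ with $\mathfrak{so}(\widetilde H)$ by
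$$(z\wedge z')(\eta)=(z,\eta)z'-(z',\eta)z .$$
We use two known results.

* **(L1)** (Looijenga–Lunts [LL], Verbitsky [Ve].) The algebra $\mathfrak{so}(\widetilde H)$ acts on $H^*(X,\mathbb R)$, compatibly with the gradings. The element $h=-2\,\mathbf a\wedge\mathbf b$ acts on $H^i$ by $i-2n$. For $\mu\in\Lambda_{\mathbb R}$, the element $\mu\wedge\mathbf b$ acts by cup product with $\mu$. The subalgebra $\mathfrak{so}(\Lambda_{\mathbb R})$ acts by derivations extending its standard action on $H^2$.
* **(L2)** (Beckmann [Be1, Be2], Markman [Ma3].) The class $v=\mathrm{td}_X^{1/2}$ is killed by every element of $\mathfrak{so}(\widetilde H)$ that kills $\mathbf a+r\mathbf b$.

Statement (L2) expresses that $\mathcal O_X$ is atomic with extended Mukai vector $\mathbf a+r\mathbf b$. It is deformation invariant, so it does not require $X$ to be projective.

If $q(\ell)\ge0$, there is nothing to prove. Otherwise put
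$$\rho=-q(\ell),\qquad t=\sqrt{2r/\rho},\qquad s=t\rho=\sqrt{2r\rho}.$$
Define
$$K=\{\gamma\in H^{2n}(X,\mathbb R):\ \mu\gamma=0\text{ for all }\mu\in\ell^\perp\subset\Lambda_{\mathbb R}\},\qquad\langle\gamma,\gamma'\rangle=(-1)^n\int_X\gamma\gamma' .$$

*Step 1: $\langle\ ,\ \rangle$ is positive definite on $K$.*

The space $\ell^\perp$ contains a positive three-dimensional subspace. The connected group generated by $\mathfrak{so}(\Lambda_{\mathbb R})$ is transitive on such subspaces of $\Lambda_{\mathbb R}$. By (L1) it acts on cohomology by graded ring automorphisms, and it preserves $\int_X$ by the Fujiki relation. So it suffices to treat a real class $\gamma\ne0$ of degree $2n$ that is killed by $\sigma$, by $\bar\sigma$ and by a Kähler class.

For $i<n$, multiplication by $\sigma^{n-i}$ is an isomorphism $\Omega^i_X\to\Omega_X^{2n-i}$. Hence multiplication by $\sigma$ is injective on $H^{i,2n-i}$. This and its conjugate show that $\gamma$ has type $(n,n)$. It is also primitive, so the Hodge–Riemann relations give $\langle\gamma,\gamma\rangle>0$.

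*Step 2: the component $w\in H^{2n}$ of $V=e^{t\ell}v$ lies in $K$, and $\langle w,w\rangle=n+1$.*

We have
$$\exp(t\,\ell\wedge\mathbf b)(\mathbf a+r\mathbf b)=\mathbf a+t\ell+\bigl(r-\tfrac12t^2\rho\bigr)\mathbf b=\mathbf a+t\ell .$$
By (L2), $V$ is therefore killed by $z\wedge z'$ whenever $z$ and $z'$ are orthogonal to $\mathbf a+t\ell$. The vectors $\mathbf a$, $\mathbf b'=\mathbf b-\ell/s$, and all $\mu\in\ell^\perp$ are orthogonal to $\mathbf a+t\ell$.

The operator $\mathbf a\wedge\mathbf b'$ is $-h/2$ plus an operator of degree $-2$. So $h$ kills the nonzero component of $V$ of highest degree. Thus $V$ has no components of degree greater than $2n$.

The operator $\mu\wedge\mathbf b'$ is cup product with $\mu$ plus an operator of degree $0$. The degree $2n+2$ part of the equation $(\mu\wedge\mathbf b')V=0$ is therefore $\mu w=0$. Hence $w\in K$.

The odd Chern classes of $X$ vanish rationally. So $e^{-t\ell}v$ is obtained from $V$ by multiplying its degree $2i$ component by $(-1)^i$. Consequently
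$$\langle w,w\rangle=\int_X(e^{-t\ell}v)(e^{t\ell}v)=\int_X\mathrm{td}_X=n+1 .$$

*Step 3: the Cauchy–Schwarz inequality.*

Every $\mu\in\ell^\perp$ restricts to zero on $P$, so $[P]\in K$. The normal bundle of $P$ is $\Omega_P$, which gives
$$\langle[P],[P]\rangle=n+1 .$$

Let $H$ be the hyperplane class of $P$. Then $\ell|_P=-\rho H$, and
$$v|_P=\bigl(\mathrm{td}(T_P)\,\mathrm{td}(\Omega_P)\bigr)^{1/2}=e^{-(n+1)H/2}\,\mathrm{td}_P .$$
Using the polynomial identity $\int_Pe^{zH}\mathrm{td}_P=\binom{z+n}n$, we find
$$\langle w,[P]\rangle=(-1)^n\binom{-s+\frac{n-1}2}{n}=\binom{s+\frac{n-1}2}{n}.$$
The Cauchy–Schwarz inequality in $K$ now gives
$$\binom{s+\frac{n-1}2}{n}\le n+1 .$$
The left side is strictly increasing for $s\ge\frac{n-1}2$, and it equals $n+1$ at $s=\frac{n+3}2$. Hence $s\le\frac{n+3}2$, which is the inequality $\rho\le(n+3)^2/(8r)$.

If equality holds, then $t=4r/(n+3)$ and $\langle w-[P],w-[P]\rangle=0$. So $[P]=w$. ∎

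## 7. Proof of Theorem C

Let $n=2$ and $\theta=\int_X\mathrm{td}_X^{1/2}$. The definition of $r$ gives $\int c_2\alpha^2=24\,c\,r\,q(\alpha)$. We use the known formulas
$$\theta=\frac{c\,r^2}{2}=\frac{992-4b_2+b_3}{1152}.$$
The first is the Hitchin–Sawon identity [HS]. The second follows from $\chi(\mathcal O_X)=3$ and Salamon's relation $\int c_4=48+12b_2-3b_3$; see [Gu].

Moreover $b_2\le23$ [Gu], $4\mid b_3$ [Fu], and $\theta<1$ [Ji]. Thus
$$1152\,\theta\in4\mathbb Z,\qquad 900\le1152\,\theta<1152 .\tag{7}$$
In particular $r\ge5/(4\sqrt c)$.

The cone $\overline{NE}_1(X)$ is generated by its extremal rays. Those of nonnegative square lie in the closed positive cone, hence in the closed cone generated by $S$.

Consider an extremal ray of negative square. Some integral class in $\mathrm{Pos}(X)$ is negative on it, and such a class is big [Hu]. So there is an effective divisor $D$ that is negative on the ray. Apply the cone and contraction theorems [KM, Theorem 3.7] to the klt pair $(X,\varepsilon D)$, as in [HT1]. The ray is rational, and it has an extremal contraction $f$. This contraction is birational, since all contracted curves lie in $D$.

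Let $R\in\Lambda^\vee$ be the primitive generator of the ray, and put $\rho=-q(R)$. We must show that $\rho\le\frac52\sqrt c$.

*Suppose $f$ is small.* By Wierzba–Wiśniewski [WW], it contracts a Lagrangian $\mathbb P^2$. The class of a line is a positive integer multiple of $R$. Theorem B gives
$$\rho\le\frac{25}{8r}\le\frac52\sqrt c .$$

*Suppose $f$ is divisorial.* Let $E$ be its exceptional prime divisor. For every ample $H$ on the target, $\int E\,(f^*H)^3=0$, so $q(E,f^*H)=0$. The classes $f^*H$ span $R^\perp\cap NS(X)_{\mathbb R}$, so $E$ is proportional to $R$.

The reflection in a prime divisor of negative square is integral [Ma2, Theorem 1.1]. Hence $Z=2R/\rho\in\Lambda$, as in §4. Consider the positive integers
$$z=\int_XZ^4=\frac{48\,c}{\rho^2},\qquad g=-\int_Xc_2Z^2 .$$
Riemann–Roch gives $\chi(Z)=3+(z-g)/24$, so $g\equiv z\pmod{24}$. The formulas above give $3g^2/z=1152\,\theta$. By (7),
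$$300z\le g^2<384z .$$
For $1\le z\le7$, the only pair satisfying both this inequality and the congruence is $(z,g)=(2,26)$. It gives $1152\,\theta=1014$, which is not divisible by $4$, contrary to (7).

Therefore $z\ge8$, and $\rho\le\sqrt{6c}<\frac52\sqrt c$. ∎
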